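# Schrödinger Operators with Smooth Bounded Fields: Shortest Loops and the Sharp Remainder in Pointwise Spectral Asymptotics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the exact order of the remainder in the high-energy asymptotics of the spectral function of Schrödinger operators in $\mathbb R^d$, $d\ge2$. The magnetic field and the electric potential are $O(|x|^{-\beta})$ and $O(|x|^{-\gamma})$ together with all their derivatives, $\beta,\gamma\ge 0$. Without magnetic field and without decay, two terms hold and the optimal remainder is $O(\lambda^{(d-3)/2})$. The expansion is complete throughout the class if and only if $\beta,\gamma\ge1$. In every case the order is determined by the shortest loop which the fields can create.

## 0. Introduction

Let $e(x,y,\lambda)$ be the kernel of the spectral projector $\mathbf 1_{(-\infty,\lambda]}(H)$ of
$$H=(D-A)^2+V,\qquad D=-i\nabla, \tag{0.1}$$
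in $L^2(\mathbb R^d)$, $d\ge2$, with smooth real $A$ and $V$. Denote by $\mathcal B^\gamma$ the class of real functions satisfying $|\partial^\alpha V|\le C_\alpha\langle x\rangle^{-\gamma}$ for all $\alpha$. Differentiation is not required to improve the decay. Our standing assumption is
$$F_{jl}:=\partial_jA_l-\partial_lA_j\in\mathcal B^\beta,\qquad V\in\mathcal B^\gamma,\qquad \beta,\gamma\ge0. \tag{0.2}$$

If $e^{-tH}(x,x)\sim(4\pi t)^{-d/2}\sum u_j(x)t^j$, so that $u_0=1$ and $u_1=-V$, then the formal series for $e(x,x,k^2)$ is
$$\sum_{j\ge0}a_j(x)k^{d-2j},\qquad a_j=\frac{(4\pi)^{-d/2}u_j}{\Gamma(\frac d2-j+1)}. \tag{0.3}$$
The problem is to determine how much of this series is valid.

The general theory gives the first term with remainder $O(k^{d-1})$ [H1]. This improves to $o(k^{d-1})$ in the absence of geodesic loops [Sa, SZ]. The whole series is valid in the following cases:

- compactly supported potentials [PoS, Va] (see also [Ro, I2] for related results on decaying perturbations);
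- periodic and many almost periodic potentials [PaS];
- all $V\in\mathcal B^0$ when $d=1$ [GPS].

Parnovski and Shterenberg [PaS] conjectured completeness for $A=0$ and every $V\in\mathcal B^0$. The authors of [GPS] expect to need additional restrictions on $V$ when $d\ge2$. For general $V\in\mathcal B^0$, $d\geq 2$, we know of no published estimate which reaches even the second term.

We determine the optimal remainder for every pair $(\beta,\gamma)$. Put
$$\nu=\min\Bigl(\frac1{(1-\beta)_+},\frac2{(1-\gamma)_+}\Bigr)\in[1,\infty]. \tag{0.4}$$
Then (Theorem 1.3)
$$e(x,x,k^2)=\sum_{2j<\nu+1}a_j(x)k^{d-2j}+O(k^{d-1-\nu}), \tag{0.5}$$
and the expansion is complete if $\nu=\infty$. For finite $\nu$ the $O$ cannot be replaced by $o$, whatever smooth principal part one uses (Theorem 4.2). In particular, for $A=0$ and $V\in\mathcal B^0$,
$$e(x,x,k^2)=a_0\Bigl(k^d-\frac d2V(x)k^{d-2}\Bigr)+O(k^{d-3})$$
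uniformly in $x$, and this is best possible. Among the classes $\mathcal B^\gamma$, the statement conjectured in [PaS] therefore holds exactly for $\gamma\ge1$.

The guiding idea comes from Ivrii [I1]. Pointwise asymptotics are governed by the loops into which the *field* bends the trajectories, even when the metric has no loops. In [I1] these are the cyclotron loops of a strong magnetic field. Here the fields are fixed and the energy grows. Over a distance $R$ a particle with momentum $k$ turns by $O(R^{1-\beta}k^{-1}+R^{1-\gamma}k^{-2})$, so one expects no loop shorter than $ck^\nu$. This suggests (0.5).

Sharpness requires a positive fraction of all rays from $x$ to return after a distance $\asymp k^\nu$, and to return in phase. A magnetic field does this directly. A bounded electric potential cannot exert a constant force on a wide beam. We turn the beam instead by $k$ successive diffraction gratings, each of which deflects it by an angle $\asymp k^{-1}$ without loss.

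Deflection by a sequence of Bragg pulses is familiar in atom optics. Reading off a potential from a prescribed wave function goes back to von Neumann and Wigner, and passing from one mode to the next across a layer resembles Meshkov's construction [Me]. Lenses and periodic barriers in annular blocks were recently used by Becker and Yang [BY] to produce pure point spectrum.

### Plan of the paper

Section 1 proves (0.5). Section 2 treats the pilot-model, a one-dimensional lossless grating. In Section 3 we arrange gratings, or a magnetic field, along a family of loops and obtain quasimodes focused at the origin. In Section 4 we superpose infinitely many scales and prove sharpness.

## 1. Pointwise asymptotics: general operators

### 1.1. Set-up

After a translation $x=0$. All constants will depend only on the seminorms in (0.2). We replace $\beta,\gamma$ by $\min(\beta,1),\min(\gamma,1)$, which does not change $\nu$. We also add a constant to $H$, so that $V=V_\infty+V'$ with $V'\in\mathcal B^\gamma$ and $V_\infty=1+\sup|V'|$. This only shifts $\lambda$ and re-expands (0.3).

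Since $e(0,0,\lambda)$ is gauge invariant, we may take $A_l(x)=\sum_j\int_0^1tx_jF_{jl}(tx)\,dt$. Then
$$|\partial^\alpha A|\le C_\alpha\langle x\rangle^{1-\beta},\qquad (1+x\cdot\nabla)A_l=\sum_jx_jF_{jl}. \tag{1.1}$$

Let $N(\kappa)$ be the odd extension of $e(0,0,\kappa^2)$, $\kappa>0$. The diamagnetic bound on the heat kernel gives
$$|N(\kappa)|\le C\langle\kappa\rangle^d. \tag{1.2}$$
The Fourier transform of $dN$ is $2\cos(s\sqrt H)(0,0)$.

Fix an even Schwartz function $\rho$ with $\hat\rho$ supported in $[-1,1]$ and equal to $1$ on $[-\frac12,\frac12]$, and write $\rho_R=R\rho(R\,\cdot)$. The Hadamard parametrix [H2, §17.4] yields the classical expansion
$$(N*\rho)(k)\sim\sum_ja_j(0)k^{d-2j},\qquad (dN*\rho)(k)=O(k^{d-1}). \tag{1.3}$$

We also fix a real even Schwartz function $m$, positive on $[0,2]$, with $m(1)=1$ and $\operatorname{supp}\hat m\subset[-1,1]$.

### 1.2. Preparatory estimate

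We use the higher order Mourre estimate ([JMP]; see [ABG, BGS] for this form of the hypotheses).

**Proposition 1.1.** *Let $P,Q$ be self-adjoint and let $\theta\mapsto e^{i\theta Q}(P+i)^{-1}e^{-i\theta Q}$ be $C^\infty$ in norm. Assume that $i[P,Q]\ge\frac12$ on the spectral subspace $\{|P|\le\frac12\}$. Then for every $n$ there is $s$ such that $\langle Q\rangle^{-s}(P-z)^{-n}\langle Q\rangle^{-s}$ is bounded for $|\operatorname{Re}z|\le\frac14$, $\operatorname{Im}z\ne0$.*

By Stone's formula, the spectral measure of a vector $\varphi$ then has a density $p$ on $(-\frac14,\frac14)$ with
$$|p^{(n)}|\le C_n\|\langle Q\rangle^{s_n}\varphi\|^2. \tag{1.4}$$
The constants are uniform over any family of pairs $(P,Q)$ for which the $\theta$-derivatives are uniformly bounded. To see this, apply the proposition to the direct sum of an arbitrary sequence from the family.

The next statement expresses the absence of short loops.

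**Proposition 1.2.** *There is $\epsilon_0>0$ with the following property. Let $\psi$ be a Schwartz function with $\operatorname{supp}\hat\psi\subset\{\frac12\le|s|\le2\}$. Then*
$$\int\psi\bigl(R(k-\kappa)\bigr)\,dN(\kappa)=O(k^{-\infty}), \tag{1.5}$$
*uniformly in $R\ge1$ satisfying*
$$R^{1-\beta}\le\epsilon_0k,\qquad R^{1-\gamma}\le\epsilon_0k^2. \tag{1.6}$$

*Proof.* (i) *Truncation.* Take $\chi\in C_0^\infty(B(0,4))$ with $0\le\chi\le1$ and $\chi=1$ on $B(0,3)$. Let $H_R$ have the coefficients $A_R=\chi(x/R)A$ and $V_R=V_\infty+\chi(x/R)V'$. By finite speed of propagation we may replace $N$ in (1.5) by the corresponding function $N_R$, which also obeys (1.2).

By (1.1) and induction on $j$,
$$|\partial^\alpha(x\cdot\nabla)^jA_R|\le C_{j\alpha}R^{\max(j,1)-\beta},\qquad |(x\cdot\nabla)^jV_R|\le C_jR^{\max(j,1)-\gamma}. \tag{1.7}$$

(ii) *Commutators.* Let $G=\frac12(x\cdot D+D\cdot x)$. Then $e^{i\theta G}H_Re^{-i\theta G}=e^{-2\theta}D^2+W(\theta)$, where
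$$W(\theta)=-2e^{-\theta}A_R(e^\theta x)\cdot D+\bigl(i\operatorname{div}A_R+|A_R|^2+V_R\bigr)(e^\theta x).$$
By (1.6) and (1.7), $W^{(j)}(0)=w_j\cdot D+w_j'$ with
$$|w_j|\le C_j\epsilon_0kR^{(j-1)_+},\qquad |w_j'|\le C_j\epsilon_0k^2R^{(j-1)_+}.$$

For small $\epsilon_0$ this has three consequences. The norms $\|(H_R+k^2)u\|$ and $\|(D^2+k^2)u\|$ are uniformly equivalent. Next,
$$i[H_R,G]=2H_R-2W(0)-W'(0)\ge2H_R-\tfrac14(H_R+k^2). \tag{1.8}$$
Finally,
$$\|(\operatorname{ad}_G^jH_R)u\|\le C_jR^{j-1}\|(H_R+k^2)u\|,\qquad j\ge1. \tag{1.9}$$

Set $P=Rk^{-2}(H_R-k^2)$ and $Q=G/R$. Since $k^{-2}(H_R+k^2)=P/R+2$, estimate (1.9) shows that each $(\operatorname{ad}^j_QP)(P+i)^{-1}$ is bounded uniformly in $k$ and $R$. Hence so is each $\theta$-derivative in Proposition 1.1. On $\{|P|\le\frac12\}$ we have $H_R\ge k^2/2$, so (1.8) gives $i[P,Q]\ge\frac12$ there. Thus (1.4) holds uniformly.

(iii) *The vector.* Take $\varphi=m(\sqrt{H_R}/k)\delta_0$. It is supported in $\{|x|\le1/k\}$, and $\|H_R^j\varphi\|\le C_jk^{2j+d/2}$ by (1.2). Elliptic estimates in the unit ball give $\|\partial^\alpha\varphi\|\le C_\alpha k^{|\alpha|+d/2}$. Therefore $\|Q^n\varphi\|\le C_nk^{d/2}$.

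The spectral measure of $\varphi$, in the variable $\kappa>0$, is $m(\kappa/k)^2dN_R(\kappa)$. Introduce $t=R(\kappa/k-1)$, so that $P$ corresponds to $2t+t^2/R$. By (1.4), on $|t|\le\frac1{10}$ the measure $dN_R$ has a density in $t$ whose derivatives of every order are $O(k^d)$.

(iv) *Conclusion.* The integrand in (1.5) is $\psi(-kt)$. Split the integral by a smooth cut-off supported in $|t|\le\frac1{10}$ and equal to $1$ for $|t|\le\frac1{20}$. The inner part is $O(k^{-\infty})$ by Taylor's formula, because all moments of $\psi$ vanish. The outer part is $O(k^{-\infty})$ by (1.2), the decay of $\psi$, and the inequality $|t|\ge|\kappa/k-1|$. ∎

### 1.3. Tauberian estimate

Let $T$ be a power of $2$ with $T\asymp ck^\nu$, where $c$ is small. If $\nu=\infty$, take $T\asymp k^n$ with arbitrary $n$. For large $k$, condition (1.6) holds for all $R\le T$, with $k$ replaced by any $k'\in[k/2,2k]$.

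Both $2\rho(2\,\cdot)-\rho$ and its decaying primitive are admissible functions $\psi$ in Proposition 1.2. Summing over $R=1,2,4,\dots,T/2$, we obtain on $[k/2,2k]$
$$N*\rho_T=N*\rho+O(k^{-\infty}),\qquad dN*\rho_T=dN*\rho+O(k^{-\infty})=O(k^{d-1}). \tag{1.10}$$

Choose a Schwartz function $\rho^+\ge0$, positive on $[-1,1]$, whose Fourier transform is supported in $[-\frac12,\frac12]$. Then $dN*\rho^+_T=(dN*\rho_T)*\rho_T^+$. By (1.10) and (1.2) this is $O(k^{d-1})$ on $[3k/4,3k/2]$. So every interval of length $1/T$ there has $dN$-mass $O(k^{d-1}/T)$, and
$$|N(k)-(N*\rho_T)(k)|\le\int|N(k)-N(k-\kappa)|\,|\rho_T(\kappa)|\,d\kappa\le Ck^{d-1}/T.$$

### 1.4. Main theorem

Together with (1.3) and (1.10), this proves the following.

**Theorem 1.3.** *Assume (0.2).*

(i) *If $\nu<\infty$, then (0.5) holds as $k\to\infty$.*

(ii) *If $\beta,\gamma\ge1$, then (0.3) is a complete asymptotic expansion of $e(x,x,k^2)$.*

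*The estimates are locally uniform in $x$. They are uniform in $x\in\mathbb R^d$ if $\beta=0$, $\gamma=0$, or if $A=0$, $\gamma=0$.*

**Corollary 1.4.** *If $\nu<\infty$, then for $0\le r\le k^2/2$*
$$e(x,x,k^2+r)-e(x,x,k^2-r)\le C(k^{d-2}r+k^{d-1-\nu}). \tag{1.11}$$

## 2. Loops: pilot-model

The model for one grating is the equation
$$i\partial_\tau w=-\partial_\eta^2w-w+W(\tau,\eta)w \tag{2.1}$$
with $w$ and $W$ $2\pi$-periodic in $\eta$. For $W=0$ it has the stationary solutions $e^{\pm i\eta}$. We want to convert one into the other. The conversion must be exact, because it will be repeated $k$ times.

**Proposition 2.1.** *For all small $\varepsilon>0$ there are a smooth real $W$ and a smooth solution $w$ of (2.1) such that*
$$w=e^{-i\eta}\ \ (\tau\le-1/\varepsilon),\qquad w=-ie^{i\eta}\ \ (\tau\ge1/\varepsilon),\qquad W=0\ \ (|\tau|\ge1/\varepsilon),$$
$$|\partial^\alpha w|\le C_\alpha,\qquad |\partial^\alpha\partial_\tau w|+|\partial^\alpha W|\le C_\alpha\varepsilon. \tag{2.2}$$

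*Proof.* In this proof $O(\varepsilon)$ refers to all derivatives, and $\langle\cdot\rangle$ is the mean in $\eta$.

(i) *Static grating.* The operator $-\partial_\eta^2+2b\cos2\eta$ preserves the span of the $\cos(2n+1)\eta$ and the span of the $\sin(2n+1)\eta$. By analytic perturbation theory its lowest eigenvalues on these spaces are $1+b+O(b^2)$ and $1-b+O(b^2)$.

Hence there is $W_1=2b\cos2\eta+b'=O(\varepsilon)$ such that $-\partial_\eta^2+W_1$ has eigenvalues exactly $1+\varepsilon$ and $1-\varepsilon$. The corresponding real eigenfunctions are $\mathsf c=\cos\eta+O(\varepsilon)$ and $\mathsf s=\sin\eta+O(\varepsilon)$, normalized by $\langle\mathsf c^2\rangle=\langle\mathsf s^2\rangle=\frac12$. Then
$$w_1=e^{-i\varepsilon\tau}\mathsf c+e^{i\varepsilon\tau}\mathsf s$$
solves (2.1) with $W=W_1$, and $\langle|w_1|^2\rangle=1$.

Let $\tau_0=\pi/(4\varepsilon)$ and $w_0=e^{i\eta-i\pi/4}$. For $\tau_0\le\tau\le\tau_0+1$ we have $w_1=w_0+O(\varepsilon)$. So on this strip $w_1=w_0\sqrt{\varrho_1}\,e^{i\theta_1}$, with periodic $\varrho_1=1+O(\varepsilon)$ and $\theta_1=O(\varepsilon)$.

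(ii) *Switching the grating off.* A function $w=w_0\sqrt\varrho\,e^{i\theta}$ with $\varrho>0$ solves (2.1) with $W=(iw_\tau+w_{\eta\eta}+w)/w$. This $W$ is real if and only if
$$\varrho_\tau+2J_\eta=0,\qquad J:=\varrho(1+\theta_\eta). \tag{2.3}$$
In particular (2.3) holds for the pair $\varrho_1,J_1$ corresponding to $w_1$.

Let $\chi(\tau)$ be a cut-off equal to $1$ near $\tau_0$ and to $0$ near $\tau_0+1$. Put
$$\varrho=1+\chi(\varrho_1-1),\qquad J=1+\chi(J_1-1)-\tfrac12\chi'\,\partial_\eta^{-1}(\varrho_1-1)+c(\tau).$$
Here $\partial_\eta^{-1}$ is the periodic primitive with mean zero, which exists since $\langle\varrho_1\rangle=1$. The function $c(\tau)$ is determined by $\langle J/\varrho\rangle=1$. It is $O(\varepsilon)$ and vanishes near both ends of the strip. Then $\varrho_\tau+2J_\eta=0$.

Finally set
$$\theta=\chi(\tau)\theta_1(\tau,0)+\int_0^\eta(J/\varrho-1)\,d\eta'.$$
This function is periodic, and (2.3) holds. The resulting $w$ equals $w_1$ near $\tau_0$ and $w_0$ near $\tau_0+1$. Moreover $w=w_0+O(\varepsilon)$, so $W=O(\varepsilon)$.

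(iii) Take $w=w_1$ on $[0,\tau_0]$ and $w=w_0$ on $[\tau_0+1,\infty)$. Extend by $w(-\tau,\eta)=\overline{w(\tau,\eta)}$ and $W(-\tau,\eta)=W(\tau,\eta)$. This symmetry preserves both (2.1) and $w_1$. It remains to multiply $w$ by $e^{-i\pi/4}$ and to note that $\tau_0+1\le1/\varepsilon$. ∎

## 3. Loops: quasimodes

Throughout this section
$$k\in4\mathbb N\ \text{ is large},\qquad L\ge k,\qquad kL-\tfrac{(d-1)\pi}4\in2\pi\mathbb Z,\qquad h=\pi/k, \tag{3.1}$$
and $X=x/L$. Functions of $X$ are differentiated in $X$ unless we write $\nabla_x$.

### 3.1. Classical dynamics

Write $X=(X_1,X')$ and
$$\zeta=2X_1+i(|X|^2-1),\qquad f=\arg\zeta,\qquad g=\frac{|X'|}{1+|X|^2}.$$
Fix a compact shell $\mathcal T=\{g_1\le g\le g_2\}$ with $0<g_1<g_2<\frac12$. On $\mathcal T$ we have $\zeta\ne0$, $X'\ne0$ and $\nabla g\ne0$. Direct calculation gives
$$\nabla f=\frac{4X_1X-2(|X|^2-1)e_1}{|\zeta|^2},\qquad |\nabla f|=\frac2{|\zeta|},\qquad \nabla f\cdot\nabla g=0.$$

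The part $|X|\ge1$ of $\mathcal T$ is $\{0\le f\le\pi\}$. The level surfaces $\Sigma_\sigma=\{f=\sigma\}$ with $\sigma=0$ and $\sigma=\pi$ lie on the unit sphere, in $X_1>0$ and $X_1<0$ respectively.

Put $n=\nabla f/|\nabla f|$. Its integral curves are the circles $g=\mathrm{const}$ in the meridian half-planes. They leave the unit sphere radially on $\Sigma_0$ and re-enter it radially at the mirror points of $\Sigma_\pi$. Joined to the origin by two radii, they form our loops.

Take $0\le a_*\in C_0^\infty((g_1,g_2))$, not identically zero, and put
$$a=a_*(g)\,|X'|^{1-d/2}\,|\nabla g|^{1/2}.$$
In a meridian half-plane $|\nabla g|\,n=\pm\nabla^\perp g$. Hence $\operatorname{div}(a^2n)=0$, and so
$$2n\cdot\nabla a+a\operatorname{div}n=0. \tag{3.2}$$
The function $a$ depends only on $|X_1|$ and $|X'|$. We fix a cut-off $\chi_1=\chi_1(g)$ supported in the interior of $\mathcal T$ and equal to $1$ near $\operatorname{supp}a$.

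Let $r(X,\sigma)$ be the signed distance to $\Sigma_\sigma$, positive on the side $f>\sigma$. It is smooth in $(X,\sigma)$ for small $|f(X)-\sigma|$, and $|\nabla r|=1$. Also $r(X,0)=|X|-1$ and $r(X,\pi)=1-|X|$. On $\Sigma_\sigma$,
$$\nabla r=n,\qquad \Delta r=\operatorname{div}n,\qquad \partial_\sigma r=-1/|\nabla f|=-|\zeta|/2. \tag{3.3}$$

The differentials of $\operatorname{Re}\zeta$ and $\operatorname{Im}\zeta$ are independent where $X'\ne0$. So $|\zeta|$ has a non-zero gradient along $\Sigma_\sigma$. Differentiating $|\nabla r|^2=1$ in $\sigma$, we conclude that
$$\text{on }\Sigma_\sigma\text{ the vector }\nabla\partial_\sigma r\text{ is tangent to }\Sigma_\sigma\text{ and does not vanish.} \tag{3.4}$$

### 3.2. Electric field

Assume here that $L\ge K_0k^2$ with a large constant $K_0$. We cut $\{0\le f\le\pi\}$ into $k$ layers $lh\le f\le(l+1)h$, $0\le l<k$. In the $l$-th layer we convert $e^{ikLr(X,lh)}$ into $e^{ikLr(X,(l+1)h)}$.

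Define $s(X,\sigma,h)$ and $y(X,\sigma,h)$ by
$$s\pm hy=r(X,\sigma\pm h/2).$$
Both are smooth for small $|f-\sigma|$ and $|h|$, including $h=0$. The eikonal equation for $r$ gives
$$\nabla s\cdot\nabla y=0,\qquad |\nabla s|^2+h^2|\nabla y|^2=1.$$
At $h=0$ we have $s=r$ and $y=\frac12\partial_\sigma r$. So $|\nabla y|\ge c>0$ by (3.4).

Let $t(X,\sigma,h)$ solve
$$2\nabla s\cdot\nabla t=\pi^2|\nabla y|^2,\qquad t|_{\Sigma_\sigma}=0.$$
Since $\nabla s$ is transversal to $\Sigma_\sigma$, the solution is smooth and $t/(f-\sigma)\ge c_1>0$.

In the $l$-th layer we take $\sigma=(l+\frac12)h$. The smooth functions $\nabla t\cdot\nabla y$ and $2\nabla s\cdot\nabla a+a\Delta s$ vanish when $f=\sigma$ and $h=0$, by (3.2)–(3.4). Therefore in the layer
$$\nabla t\cdot\nabla y=O(k^{-1}),\qquad 2\nabla s\cdot\nabla a+a\Delta s=O(k^{-1}). \tag{3.5}$$

Introduce the functions of $x$
$$S=kLs,\qquad \eta=\pi Ly,\qquad \tau=(L/k)\,t.$$
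They satisfy $S\pm\eta=kLr(X,\sigma\pm h/2)$ and
$$|\nabla_xS|^2+|\nabla_x\eta|^2=k^2,\qquad \nabla_xS\cdot\nabla_x\eta=0,\qquad 2\nabla_xS\cdot\nabla_x\tau=|\nabla_x\eta|^2. \tag{3.6}$$

Apply Proposition 2.1 with $\varepsilon=4k^2/(\pi c_1L)$, which is small. Then $|\tau|\ge1/\varepsilon$ wherever $|f-\sigma|\ge h/4$. In the $l$-th layer set
$$U=(-i)^l\,a\,e^{iS}\,w(\tau,\eta),\qquad V_{k,L}=\chi_1|\nabla_x\eta|^2\,W(\tau,\eta).$$

Near $\Sigma_{lh}$ the formulas from the two adjacent layers both give $U=(-i)^la\,e^{ikLr(X,lh)}$ and $V_{k,L}=0$. So $U$ is smooth. The potential $V_{k,L}$, extended by zero, is smooth as well. All $x$-derivatives of $\tau$ and $\eta$ of positive order are bounded, so
$$|\partial_x^\alpha V_{k,L}|\le C_\alpha k^2/L. \tag{3.7}$$

By (3.6) and (2.1), the principal terms of $(-\Delta_x+V_{k,L}-k^2)U$ cancel:
$$a|\nabla_x\eta|^2\bigl(-w-iw_\tau-w_{\eta\eta}+Ww\bigr)=0.$$
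Apart from the factor $-(-i)^le^{iS}$, what remains is
$$\frac{ik}L(2\nabla s\cdot\nabla a+a\Delta s)\,w+2\nabla_xa\cdot\nabla_xw+w\,\Delta_xa$$
$$+\;a\Bigl(2(\nabla_x\tau\cdot\nabla_x\eta)w_{\tau\eta}+|\nabla_x\tau|^2w_{\tau\tau}+(\Delta_x\tau)w_\tau+(\Delta_x\eta)w_\eta\Bigr).$$

The first term is $O(1/L)$ by (3.5). The terms containing $\nabla_xa$, $\Delta_xa$, $\Delta_x\tau$ or $\Delta_x\eta$ are also $O(1/L)$. Finally, $\nabla_x\tau\cdot\nabla_x\eta$ and $|\nabla_x\tau|^2$ are $O(k^{-2})$, while $w_{\tau\eta}$ and $w_{\tau\tau}$ are $O(\varepsilon)$ by (2.2), and $k^{-2}\varepsilon=O(1/L)$. Thus
$$(-\Delta_x+V_{k,L}-k^2)U=O(1/L). \tag{3.8}$$

Since $4$ divides $k$, near the unit sphere we have $U=a\,e^{\pm ik(|x|-L)}$ for $\pm X_1>0$. We use this formula to extend $U$ to $1-h\le|X|\le1$. Estimate (3.8) persists there by (3.2) and (3.3).

Put
$$a^0(X)=|X|^{-(d-1)/2}a(X/|X|).$$
By (3.2), $a$ and $a^0$ have the same radial derivative on the unit sphere. Hence
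$$a-a^0=O\bigl((|X|-1)^2\bigr). \tag{3.9}$$

### 3.3. Magnetic field

Here no gratings are needed. Fix a small $c_2>0$. Let $s$ now be any smooth real function on $\mathcal T\cap\{-c_2\le f\le\pi+c_2\}$ which equals $|X|-1$ for $f\le2c_2$ and $1-|X|$ for $f\ge\pi-2c_2$.

Take a cut-off $\chi_0(f)$, symmetric about $\pi/2$, supported in $(c_2,\pi-c_2)$ and equal to $1$ on $[2c_2,\pi-2c_2]$. Let $\tilde n$ be the unit vector in the direction of $\chi_0n+(1-\chi_0)\nabla s$. It is uniformly close to $n$.

Let $\tilde a$ solve (3.2) with $\tilde n$ in place of $n$, and with $\tilde a=a$ on $\Sigma_0$. For small $c_2$ its support stays inside $\{\chi_1=1\}$. The reflection $X_1\mapsto-X_1$ takes the vector field $\tilde n$ to $-\tilde n$ and fixes $\Sigma_{\pi/2}$. So $\tilde a$ is even in $X_1$. Since $\tilde n$ is radial near the unit sphere, $\tilde a=a^0$ near both $\Sigma_0$ and $\Sigma_\pi$.

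The field $A_1=\chi_1(\nabla s-\tilde n)$, extended by zero, belongs to $C_0^\infty(\{|X|>1\})$. We have
$$\bigl((D_x-kA_1)^2-k^2\bigr)\bigl(\tilde ae^{ikLs}\bigr)=-L^{-2}e^{ikLs}\Delta\tilde a. \tag{3.10}$$

We will need a transversal gauge. Add to $A_1$ a smooth compactly supported radial field, placed beyond $\mathcal T$, so that the sum $A_2$ satisfies $\int_0^\infty A_2(r\omega)\cdot\omega\,dr=0$ for every unit vector $\omega$. Then $\Phi(X)=\int_0^1A_2(rX)\cdot X\,dr$ belongs to $C_0^\infty(\{|X|>1\})$. Put
$$A_{k,L}(x)=k(A_2-\nabla\Phi)(x/L),\qquad U=\tilde a\,e^{ikL(s-\Phi)}.$$
Then
$$x\cdot A_{k,L}=0,\qquad |\partial_x^\alpha\,dA_{k,L}|\le C_\alpha k/L, \tag{3.11}$$
and $((D_x-A_{k,L})^2-k^2)U=O(L^{-2})$ by (3.10).

### 3.4. Closing the loops

Let $b(\omega)$ on $S^{d-1}$ equal $a(\omega)$ for $\omega_1>0$ and $0$ otherwise. This function is smooth. Consider the solution of the Helmholtz equation
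$$u_0(x)=\Bigl(\frac{kL}{2\pi}\Bigr)^{(d-1)/2}\int_{S^{d-1}}b(\omega)e^{ikx\cdot\omega}\,d\omega. \tag{3.12}$$
Its value at the origin is $c(kL)^{(d-1)/2}$ with $c>0$, and stationary phase gives $|u_0|\le C(L/|x|)^{(d-1)/2}$.

By stationary phase and (3.1), for $\frac12\le|X|\le1$ and $\pm X_1\ge0$,
$$u_0=a^0e^{\pm ik(|x|-L)}+O\bigl((kL)^{-1}\bigr).$$
The $x$-gradient of the error is $O(1/L)$. In view of (3.9), in both the electric and the magnetic case
$$u_0-U=O(k^{-2}),\qquad \nabla_x(u_0-U)=O(k^{-1})\qquad\text{for }1-h\le|X|\le1.$$

Join $u_0$ to $U$ across this shell by a radial cut-off with $j$-th $x$-derivatives $O((k/L)^j)$. The commutator terms are
$$O\bigl((k/L)k^{-1}+(k/L)^2k^{-2}\bigr)=O(1/L).$$
We have obtained the following.

**Proposition 3.1.** *Assume (3.1). Let $H_{k,L}$ be either $-\Delta+V_{k,L}$, with $L\ge K_0k^2$, or $(D-A_{k,L})^2$. Its coefficients are supported in $L\le|x|\le C_1L$ and satisfy (3.7) or (3.11). There is $u\in C_0^\infty(B(0,C_1L))$, equal to $u_0$ in $B(0,L/2)$, such that*
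$$\|u\|\le CL^{d/2},\qquad \|(H_{k,L}-k^2)u\|\le CL^{d/2-1}.$$
*The constants do not depend on $k$ and $L$.*

## 4. Pointwise asymptotics: sharpness

### 4.1. Perturbations

The quasimode at each scale has to pass through the fields built at all smaller scales. Let
$$A^0,V^0\in C_0^\infty(\{|x|>1\}),\qquad x\cdot A^0=0,\qquad H^0=(D-A^0)^2+V^0.$$
We write $C^0$ for constants which may depend on $A^0$ and $V^0$.

**Proposition 4.1.** *Let $H$ be obtained by adding $A^0,V^0$ to the coefficients of $H_{k,L}$. For sufficiently large $k$ there is $\tilde u\in C_0^\infty(B(0,C_1L))$ which solves $(-\Delta-k^2)\tilde u=0$ in $B(0,1)$ and satisfies*
$$\|\tilde u\|\le1,\qquad \|(H-k^2)\tilde u\|\le C^0/L,\qquad |\tilde u(0)|^2\ge c\,k^{d-1}/L.$$
*Here $c>0$ does not depend on $A^0,V^0$.*

*Proof.* Let $q=(H^0-k^2)u_0$. It is supported in a fixed ball. Since $x\cdot A^0=0$, the operator $A^0\cdot D$ is a combination of the rotations $x_jD_l-x_lD_j$ with $C_0^\infty$ coefficients. Applied to (3.12), a rotation only differentiates $b$. Hence $\|q\|\le C^0L^{(d-1)/2}$.

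Let $v=-(H^0-k^2-i0)^{-1}q$. We use two standard estimates for large $k$.

- The non-trapping bound [Va]: $\|\chi(H^0-k^2-i0)^{-1}\chi\|\le C^0/k$ for a fixed $\chi\in C_0^\infty$.
- The rescaled Agmon–Hörmander bound [AH]: if $q'$ is supported in $B(0,R_0)$ and $R,R_0\ge1$, then
$$\|(-\Delta-k^2-i0)^{-1}q'\|_{L^2(B(0,R))}\le C(R_0R)^{1/2}k^{-1}\|q'\|.$$

The function $q'=(-\Delta-k^2)v$ is supported in the fixed ball. The first bound and interior elliptic estimates give $\|q'\|\le C^0\|q\|$. Since $v$ is outgoing, the second bound gives
$$\|v\|_{L^2(B(0,R))}\le C^0R^{1/2}k^{-1}L^{(d-1)/2},\qquad R\ge1. \tag{4.1}$$

Take $\chi_2\in C_0^\infty(B(0,\frac34))$ equal to $1$ on $B(0,\frac12)$, and set $\tilde u=u+\chi_2(x/L)v$ with $u$ from Proposition 3.1. Then
$$(H-k^2)\tilde u=(H_{k,L}-k^2)u+[-\Delta,\chi_2(x/L)]v.$$
On the support of $\nabla\chi_2(x/L)$ the norm of $\nabla v$ is at most $Ck\|v\|_{L^2(B(0,L))}$. By (4.1), the commutator term has norm at most $C^0L^{d/2-1}$. Also $\|\chi_2(x/L)v\|\le C^0k^{-1}L^{d/2}$.

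To estimate $v(0)$, let $\varphi=m(\sqrt{-\Delta}/k)\delta_0$. This function is radial, is supported in $\{|x|\le1/k\}$, and has norm $O(k^{d/2})$. Spherical means show that
$$\langle\phi,\varphi\rangle=m(1)\phi(0)=\phi(0)\qquad\text{whenever }(-\Delta-k^2)\phi=0\text{ in }B(0,1). \tag{4.2}$$
Applying this to $v$ and using (4.1) with $R=1$, we get
$$|v(0)|\le C^0k^{-1/2}(kL)^{(d-1)/2}=o(u_0(0)).$$
It remains to divide $\tilde u$ by $2CL^{d/2}$. ∎

### 4.2. Main theorem

**Theorem 4.2.** *Let $d\ge2$ and consider one of the two cases:*

(i) *$0\le\gamma<1$, $A=0$ and $\nu=2/(1-\gamma)$;*

(ii) *$0\le\beta<1$, $V=0$ and $\nu=1/(1-\beta)$.*

*There is an operator (0.1) with $V\in\mathcal B^\gamma$, respectively $F_{jl}\in\mathcal B^\beta$, which equals $-\Delta$ in $B(0,1)$ and has the following property. For some $c>0$ and some sequence $k_j\to\infty$,*
$$e(0,0,k_j^2+\varkappa_j)-e(0,0,k_j^2-\varkappa_j)\ge c\,k_j^{d-1-\nu},\qquad \varkappa_j=k_j^{-\nu}\log^2k_j. \tag{4.3}$$
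*Consequently*
$$\limsup_{k\to\infty}\,k^{-(d-1-\nu)}\,|e(0,0,k^2)-\mathcal N(k^2)|>0$$
*for every differentiable $\mathcal N$ with $\mathcal N'(\lambda)=O(\lambda^{d/2-1})$. Any prescribed finite set of seminorms of $V$, respectively $F$, can be made arbitrarily small.*

Since the zero field belongs to every class, the remainder in (0.5) is optimal for every pair $(\beta,\gamma)$ with $\nu<\infty$.

*Proof.* (a) *The operator.* Fix $K\ge 2\max(K_0,1)$. We choose $k_j\in4\mathbb N$ inductively, and take $L_j=Kk_j^\nu+O(k_j^{-1})$ satisfying (3.1). The coefficients will be
$$V=\sum_jV_{k_j,L_j}\quad\text{in case (i)},\qquad A=\sum_jA_{k_j,L_j}\quad\text{in case (ii)}.$$

At the $j$-th step, apply Proposition 4.1 with $H^0$ formed by the preceding terms. Take $k_j$ so large that $L_j>2C_1L_{j-1}$ and $C^0/L_j\le k_j^{-\nu}\log k_j$.

The terms have disjoint supports, and $|x|\asymp L_j$ on the $j$-th one. In case (i), $k_j^2/L_j\asymp K^{\gamma-1}L_j^{-\gamma}$. In case (ii), $k_j/L_j\asymp K^{\beta-1}L_j^{-\beta}$. So (3.7) and (3.11) give membership in the required class, and the smallness for large $K$.

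Later terms vanish on the support of the $j$-th quasimode $\tilde u$. Dropping the index $j$, we therefore have for the full operator
$$\|\tilde u\|\le1,\qquad \|(H-k^2)\tilde u\|\le k^{-\nu}\log k,\qquad |\tilde u(0)|\ge c\,k^{(d-1-\nu)/2}, \tag{4.4}$$
with $c$ independent of $j$.

(b) *The spectral measure.* By finite speed of propagation, the function $\varphi$ in (4.2) equals $m(\sqrt H/k)\delta_0$. Its spectral measure for $H$ is
$$d\mu=|m(\sqrt\lambda/k)|^2\,d_\lambda e(0,0,\lambda).$$

Let $I=(k^2-\varkappa,k^2+\varkappa]$. By (4.2), $\tilde u(0)=\langle\tilde u,\varphi\rangle$. Splitting $\varphi$ by the spectral projector of $I$, we obtain
$$|\tilde u(0)|\le\mu(I)^{1/2}+\|(H-k^2)\tilde u\|\Bigl(\int_{\mathbb R\setminus I}\frac{d\mu}{(\lambda-k^2)^2}\Bigr)^{1/2}. \tag{4.5}$$

To bound the integral, use (1.11) on dyadic intervals for $|\lambda-k^2|\le k^2/2$, and $\mu(\mathbb R)=O(k^d)$ elsewhere. Since $\varkappa\le k^{1-\nu}$, the integral is at most
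$$C\bigl(k^{d-2}\varkappa^{-1}+k^{d-1-\nu}\varkappa^{-2}+k^{d-4}\bigr)\le C'k^{d-1-\nu}\varkappa^{-2}.$$
By (4.4), the second term in (4.5) is then $O(k^{(d-1-\nu)/2}/\log k)$. Hence $\mu(I)\ge c'k^{d-1-\nu}$ for large $j$, which gives (4.3).

(c) The variation of $\mathcal N$ over $I$ is $O(k^{d-2}\varkappa)=o(k^{d-1-\nu})$. So at one of the endpoints of $I$ we have $|e-\mathcal N|\ge c''k^{d-1-\nu}$. ∎

### 4.3. Problems and remarks

**Remark 4.3.** For $A=0$ and $V\in\mathcal B^0$, estimate (1.11) is uniform in $x$. It gives
$$\|\mathbf 1_{[k^2,\,k^2+1/k]}(H)\|_{L^2\to L^\infty}\le Ck^{(d-3)/2}.$$
In particular, normalized eigenfunctions with large eigenvalue $k^2$ are $O(k^{(d-3)/2})$ uniformly. The examples of Theorem 4.2 already reach this order, up to a constant, on windows of length $2k^{-2}\log^2k$.

**Remark 4.4.** The gratings of Section 3.2 act in a direction transversal to the ray. No such direction exists for $d=1$, in agreement with the complete expansion of [GPS].

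**Problem 4.5.** Can the increments (4.3) be realized as true jumps, that is, by eigenvalues?

**Problem 4.6.** Find the optimal remainder for $e(x,y,k^2)$ with $x\ne y$.
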